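\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{definition}[theorem]{\bf Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{\bf Example}
\newtheorem{remark}[theorem]{\bf Remark}

\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bZ{\mathbb{Z}}
\def\bQ{\mathbb{Q}}
\def\t{\mathfrak{t}}
\def\cS{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Res}{Res}

\title{Moment assignments and the hard Lefschetz theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Hamiltonian torus actions with finitely many fixed points on compact symplectic manifolds. Karshon asked whether such manifolds satisfy the hard Lefschetz theorem. We answer this affirmatively, in all dimensions, in two situations: when some generic component of the moment map is index-increasing, and when the manifold admits an invariant K\"ahler structure with the same isotropy weights, whatever the class of the symplectic form. In both cases the Hodge--Riemann relations hold as well, and both statements extend to all closed infinitesimal orbit type strata. We then show that for these actions the weights and the moment assignment determine the integral equivariant cohomology algebra up to finitely many possibilities. The proofs rest on a differential inequality for a matrix of Duistermaat--Heckman integrals.
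\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Ginzburg, Guillemin, and Karshon \cite{GGK} introduced assignments in order to isolate the part of a moment map that is visible on the orbit type stratification. They also asked to what extent the stratification determines the equivariant cohomology algebra. Guillemin, Sabatini, and Zara \cite{GSZ} approached this question by comparing equivariant cohomology with the algebra of polynomial assignments, and Goertsches and Mare \cite{GM} extended the comparison to topological actions.

For a Hamiltonian action with finitely many fixed points, equivariant cohomology is a subalgebra of the assignment algebra. The two agree in the GKM case \cite{GKM, GSZ}, and there is still a combinatorial description when at most two weights at any fixed point are collinear \cite{GH}. For general circle actions, however, the assignment algebra only records the number of fixed points, see \cite[Theorem 5.4]{GM}. One is then led to ask what can be deduced about the cohomology from the weights and the \emph{moment assignment}, that is, from the values of the moment map at the fixed points.

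Even the most basic properties of this cohomology are in question. Karshon asked whether a compact symplectic manifold with a Hamiltonian circle action with isolated fixed points satisfies the hard Lefschetz theorem, and Tolman asked whether its even Betti numbers are at least unimodal \cite[Problems 4.2 and 4.3]{BIRS}. Unimodality was proved in dimension eight by Cho and Kim \cite{CK} and recently in dimension ten by Cho \cite{Cho10}, where a survey of the known results can be found. In arbitrary dimension, Cho and Kim \cite{CKself} obtained hard Lefschetz when the moment map is constant on the fixed points of each index. Cho \cite{ChoIndex} obtained unimodality when the moment map is \emph{index-increasing}, meaning that of two fixed points with different Morse indices, the one of larger index lies on the higher level.

In this paper we treat both problems by means of one positivity property. Let a torus $T$ with Lie algebra $\t$ act in a Hamiltonian fashion on a compact connected symplectic manifold $(M,\omega)$ of dimension $2n$, with finite fixed point set $P$ and moment map $\Phi$. Our sign conventions are given in Section \ref{sec:basic}. Let $e_p$ be the product of the weights at $p\in P$. We call $\xi\in\t$ \emph{generic} if $e_p(\xi)\ne0$ for all $p$. Restricting the classes in $H^{2k}_T(M;\bR)$ to $P$ and evaluating them at $\xi$ gives a subspace $V_k(\xi)\subset\bR^P$.

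\begin{definition}\label{def:positive}
The action is {\rm positive} if for every generic $\xi$ and every $k$ the bilinear form
$$(x,y)\mapsto\sum_{p\in P}\frac{e^{\Phi(p)(\xi)}}{e_p(\xi)}\,x_py_p$$
is nondegenerate on $V_k(\xi)$, of signature $b_0(M)-b_2(M)+\cdots+(-1)^kb_{2k}(M)$.
\end{definition}

For $k=0$ this always holds, by the Duistermaat--Heckman formula. We say that a class $c\in H^2(M;\bR)$ satisfies the \emph{Hodge--Riemann relations} if
$$(-1)^k\int_Mc^{n-2k}x^2>0$$
for all $k\le n/2$ and all nonzero $x\in H^{2k}(M;\bR)$ with $c^{n-2k+1}x=0$. As the odd cohomology vanishes, these relations imply the hard Lefschetz theorem for $c$. Our results can be summarized as follows.

\begin{theorem}\label{main}
Consider a Hamiltonian action with finitely many fixed points as above. It is positive if one of the following conditions holds.
\begin{itemize}
\item[(a)] The component $\Phi^\xi$ is index-increasing for some generic $\xi$.
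\item[(b)] There is a $T$-invariant K\"ahler structure on $M$ which has the same weights as $\omega$ at every fixed point.
\item[(c)] The action is positive for some invariant symplectic form which has the same weights as $\omega$ at every fixed point.
\end{itemize}
Positive actions have the following properties.
\begin{itemize}
\item[(i)] The class $[\omega]$ satisfies the hard Lefschetz theorem and the Hodge--Riemann relations on $M$, and on every component of $M^K$ for every subtorus $K\subset T$.
\item[(ii)] Among all positive actions with given weights and given moment assignment, only finitely many algebras $H^*_T(M;\bZ)$ occur.
\end{itemize}
\end{theorem}

In (b) the class $[\omega]$ need not be a K\"ahler class, and in (b) and (c) the two forms need not be deformation equivalent. This should be compared with an example of Cho \cite{ChoK3}, in which hard Lefschetz is lost along a deformation of a K\"ahler form; the fixed point set of the circle action is not finite there. Case (a) is a consequence of a purely topological statement, Corollary \ref{cor:top}, in which no symplectic form appears. We do not settle Karshon's question in general. By (i), it would be enough to show that every Hamiltonian action with finitely many fixed points is positive.

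The method is borrowed from Hodge theory. Put $\phi=\Phi^\xi|_P$. The curve of flags $s\mapsto e^{s\phi/2}V_\bullet(\xi)$ satisfies Griffiths transversality, and positivity says that it stays in a period domain for all $s>0$. The estimates of Section \ref{sec:toda} are explicit versions, for this curve, of the curvature estimates of Griffiths and Schmid \cite{GrS, Sch}. They show that positivity can be neither lost nor gained in a continuous family, and this is used in Section \ref{sec:deform}. Propagating Hodge--Riemann relations by continuity is a familiar device, for instance from McMullen's work \cite{McM}. It usually requires hard Lefschetz to be known along the family, which is not needed here. In Section \ref{sec:index} we deform the linear algebra data of an index-increasing action into a direct sum of the data of projective spaces. Section \ref{sec:strata} passes from one generic $\xi$ to all of them and to the strata. The finiteness statement is proved in Section \ref{sec:finite}.

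\section{Basic facts}\label{sec:basic}

Cohomology has real coefficients unless stated otherwise. Some of our deformations leave the world of manifolds, so we begin by extracting the relevant linear algebra.

\begin{definition}\label{def:system}
A {\rm system of degree $n$} consists of a finite dimensional real vector space $E$ with a nondegenerate symmetric bilinear form $\langle\cdot,\cdot\rangle$, a flag $0=V_{-1}\subset V_0\subset\cdots\subset V_n=E$, and a self-adjoint endomorphism $\phi$, such that
$$V_k^\perp=V_{n-1-k}\quad\text{and}\quad\phi V_k\subset V_{k+1}\quad\text{for all } k<n.$$
\end{definition}

We write $\Gr_k=V_k/V_{k-1}$ and $d_k=\dim\Gr_k$, so that $d_k=d_{n-k}$. Let $L$ be the endomorphism of degree one of $\Gr=\bigoplus_k\Gr_k$ induced by $\phi$.

A symmetric bilinear form $B$ on $E$ \emph{polarizes} the flag if, for every $k$, it is nondegenerate on $V_k$ of signature $\sum_{j\le k}(-1)^jd_j$. Equivalently, $B$ is nondegenerate on every $V_k$ and $(-1)^kB$ is positive definite on the $B$-orthogonal complement of $V_{k-1}$ in $V_k$. The system is called \emph{positive} if
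$$B_s(x,y):=\langle e^{s\phi}x,y\rangle$$
polarizes the flag for all $s>0$.

Fix a basis $x_1,\ldots,x_N$ of $E$ adapted to the flag, with $x_i\in V_{k_i}\setminus V_{k_i-1}$. Taking determinants in this basis, we put
\begin{equation}\label{eq:f}
f(s):=\prod_{k=0}^n\det(B_s|_{V_k}),\qquad G(s):=\big(s^{k_i+k_j-n}B_s(x_i,x_j)\big)_{i,j}.
\end{equation}
Since $\langle\phi^lx_i,x_j\rangle=0$ for $l<n-k_i-k_j$, the matrix $G(s)$ is an entire function of $s$. Its submatrix $G_k(s)$ with indices $k_i,k_j\le k$ is called a \emph{leading block}. For $s>0$ it is congruent to $B_s|_{V_k}$. We say that $G(s)$ polarizes if its leading blocks are nondegenerate with the signatures above.

\begin{example}\label{ex:manifold}
Let $T$ act smoothly, with finite fixed point set $P$, on a compact oriented manifold $M$ of dimension $2n$ with $H^{\rm odd}(M)=0$. Let $e_p$ be the equivariant Euler class of $T_pM$, let $\xi$ be generic, and let $\varpi\in H^2_T(M)$. Put
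$$E=\bR^P,\qquad\langle x,y\rangle=\sum_{p\in P}\frac{x_py_p}{e_p(\xi)},\qquad V_k=V_k(\xi),$$
and let $\phi$ be multiplication by the function $\phi_p=\varpi|_p(\xi)$. By Borel localization, a homogeneous basis $a_1,\ldots,a_N$ of the free module $H_T^*(M)$ evaluates to a basis of $E$. Hence $\Gr_k=H^{2k}(M)$. By the localization formula \cite{AB}, for $x\in V_i$ and $y\in V_j$ the number $\langle x,y\rangle$ vanishes if $i+j<n$ and is the Poincar\'e pairing if $i+j=n$. We thus have a system of degree $n$, denoted $\cS(\xi)$. The map $L$ is multiplication by the image of $\varpi$ in $H^2(M)$. The matrix $G(s)$ of this system is the value at $s\xi$ of
\begin{equation}\label{eq:G}
G_M:=\Big(\int_Ma_ia_je^{\varpi}\Big)_{i,j},
\end{equation}
which is an entire function on $\t$.
\end{example}

In the Hamiltonian case, $\varpi$ will be the equivariant symplectic class. We choose the sign of the moment map such that $\varpi|_p=\Phi(p)$ and $\Phi=\Phi(p)-\frac12\sum_jw_j|z_j|^2$ near a fixed point $p$ with weights $w_1,\ldots,w_n$. The action is positive if and only if all the systems $\cS(\xi)$ are positive.

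\begin{definition}\label{def:morse}
A {\rm Morse decomposition with gap $\delta>0$} of a system is an orthogonal, $\phi$-invariant decomposition $E=E_0\oplus\cdots\oplus E_n$ such that:
\begin{itemize}
\item[(i)] $(-1)^j\langle\cdot,\cdot\rangle$ is positive definite on $E_j$;
\item[(ii)] each $V_k$ is the graph of a linear map $\Gamma_k:\bigoplus_{j\le k}E_j\to\bigoplus_{j>k}E_j$;
\item[(iii)] $\Gamma_k$ maps any eigenvector of $\phi$ with eigenvalue $a$ to a sum of eigenvectors with eigenvalues at most $a-\delta$.
\end{itemize}
\end{definition}

By (i), $\phi$ is diagonalizable and $E$ carries a Euclidean inner product. We measure linear maps in the corresponding Hilbert--Schmidt norm.

\begin{lemma}\label{lem:large}
Given a Morse decomposition with gap $\delta$, the form $B_s$ polarizes the flag for every $s>0$ such that $e^{-\delta s/2}\|\Gamma_k\|<1$ for all $k$.
\end{lemma}

\begin{proof}
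The form $B_s|_{V_k}$ is isometric to the restriction of $\langle\cdot,\cdot\rangle$ to $e^{s\phi/2}V_k$. This space is the graph of $e^{s\phi/2}\Gamma_ke^{-s\phi/2}$, a map of norm at most $e^{-\delta s/2}\|\Gamma_k\|<1$. The form is therefore represented by a diagonal matrix with $d_j$ entries $(-1)^j$ for each $j\le k$, plus a symmetric matrix of norm less than one.
\end{proof}

Consequently, a system with a Morse decomposition is positive if and only if $f$ has no zero in $(0,\infty)$.

\begin{lemma}\label{lem:ham}
Consider a Hamiltonian action with finite fixed point set and a generic $\xi$. Let $\lambda_p$ be the number of weights at $p$ which are negative on $\xi$. Then the spaces $E_j$ of functions supported on $\{p\mid\lambda_p=j\}$ form a Morse decomposition of $\cS(\xi)$.
\end{lemma}

\begin{proof}
The sign of $e_p(\xi)$ is $(-1)^{\lambda_p}$. By Morse theory for $-\Phi^\xi$, see \cite{Ki, GT}, the module $H^*_T(M;\bZ)$ has a basis $\tau_p$, $p\in P$, with the following properties. The degree of $\tau_p$ is $2\lambda_p$, its restriction to $p$ is the product $\Lambda_p$ of the weights which are negative on $\xi$, and it vanishes at all $q\ne p$ with $\phi_q\ge\phi_p$. The projection of $V_k$ to $\bigoplus_{j\le k}E_j$ is thus triangular and invertible. The preimage of the indicator function of $p$ is a combination of $\tau_p$ and of classes $\tau_q$ with $\phi_q<\phi_p$, which gives (iii).
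\end{proof}

\begin{example}\label{ex:cpn}
Let $a_0>\cdots>a_n$ be real numbers and $\chi(t)=\prod_j(t-a_j)$. Let $V_k$ be the space of polynomials of degree at most $k$ in $E=\bR[t]/(\chi)$, let $\phi$ be multiplication by $t$, and put $\langle x,y\rangle=\sum_jx(a_j)y(a_j)/\chi'(a_j)$. This is the system of a linear action on $\bC P^n$. The eigenlines of $\phi$ form a Morse decomposition, by Lagrange interpolation.

The system is positive. Indeed, let $s>0$ and let $x$ be in the kernel of $B_s|_{V_k}$. Then $e^{st}x(t)$ agrees at $a_0,\ldots,a_n$ with a polynomial of degree less than $n-k$. By Rolle's theorem, $(s+d/dt)^{n-k}x$ has $k+1$ real zeros. Hence $x=0$.
\end{example}

\section{A Schwarz type lemma}\label{sec:toda}

\subsection{The differential inequality}
Fix a system of degree $n$ and put
$$\kappa:=\sum_k(k-n/2)^2d_k.$$
If $B_s$ polarizes the flag, we identify $\Gr_k$ with the $B_s$-orthogonal complement of $V_{k-1}$ in $V_k$ and equip it with the Euclidean inner product $h_s=(-1)^kB_s$. Let $L^*$ be the adjoint of $L$ and $|\cdot|$ the Hilbert--Schmidt norm, both with respect to $h_s$. Set $\varepsilon(s):=|L|^2$.

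\begin{lemma}\label{lem:toda}
On any open interval on which $B_s$ polarizes the flag, we have
$$(\log|f|)''=-\varepsilon.$$
If $L\ne0$, we also have $(\log\varepsilon)''\ge\varepsilon/\kappa$.
\end{lemma}

\begin{proof}
The map $\phi$ is self-adjoint for $B_s$ and raises the flag by at most one step. Under the identification $E=\Gr$ it therefore has the form $L+A-L^*$, where $A$ has degree zero and is self-adjoint for $h_s$.

Let $\Pi_k$ be the $B_s$-orthogonal projection onto $V_k$. Its image is constant and its kernel is $e^{-s\phi}V_{n-1-k}$, hence
\begin{equation}\label{eq:proj}
\Pi_k'=\Pi_k\phi(1-\Pi_k).
\end{equation}
The class of $x\in V_k$ in $\Gr_k$ is represented by $\tilde x=(1-\Pi_{k-1})x$. By \eqref{eq:proj}, $\tilde x'=L^*\tilde x$, which lies in $V_{k-1}$. We differentiate $B_s(\tilde x,\tilde y)$, then the class of $\Pi_k\phi\tilde x$, and then the equation defining $L^*$. This gives the following identities on the fixed space $\Gr$:
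$$h_s'=h_s(A\,\cdot,\cdot),\qquad A'=[L,L^*],\qquad(L^*)'=[L^*,A].$$
By the first two, the second derivative of $\log|\det(B_s|_{V_k})|$ is the trace of $[L,L^*]$ on $\bigoplus_{j\le k}\Gr_j$. This trace is minus the squared norm of $L:\Gr_k\to\Gr_{k+1}$. Summing over $k$ proves the first claim.

Next, from $\varepsilon=\tr(LL^*)$ we obtain
$$\varepsilon'=\tr([A,L]L^*),\qquad\varepsilon''=|[L,L^*]|^2+|[A,L]|^2.$$
The Cauchy--Schwarz inequality gives $(\varepsilon')^2\le\varepsilon\,|[A,L]|^2$, so $(\log\varepsilon)''\ge|[L,L^*]|^2/\varepsilon$. Let $Y$ act on $\Gr_k$ as $k-n/2$. Then $[Y,L]=L$ and $|Y|^2=\kappa$, so that
$$\varepsilon^2=\big(\tr(Y[L,L^*])\big)^2\le\kappa\,|[L,L^*]|^2.$$
The second claim follows.
\end{proof}

The concavity of $\log|f|$ will be used through the following observation.

\begin{lemma}\label{lem:closed}
Let $f_m$ be nowhere vanishing functions on intervals which exhaust $(0,\infty)$, with $\log|f_m|$ concave. If they converge pointwise to a real analytic function $f_\infty\not\equiv0$, then $f_\infty$ has no zero in $(0,\infty)$.
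\end{lemma}

\begin{proof}
Given $s>0$, choose $0<a<s$ with $f_\infty(s\pm a)\ne0$, and pass to the limit in $f_m(s)^2\ge|f_m(s-a)f_m(s+a)|$.
\end{proof}

\subsection{The Hodge--Riemann relations}
We first apply Lemma \ref{lem:toda} near $s=0$.

\begin{proposition}\label{prop:hr}
If the system is positive, then $G(0)$ polarizes. Moreover, for $k\le n/2$ and every nonzero $x\in\Gr_k$ with $L^{n-2k+1}x=0$ we have
$$(-1)^k\langle L^{n-2k}x,x\rangle>0,$$
and $L^{n-2k}:\Gr_k\to\Gr_{n-k}$ is an isomorphism.
\end{proposition}

\begin{proof}
Since $\sum_j(n-2j)d_j=0$, we have
$$\sum_{k=0}^n\sum_{j\le k}(n-2j)d_j=\sum_j(n+1-j)(n-2j)d_j=2\kappa.$$
Thus \eqref{eq:f} gives
\begin{equation}\label{eq:order}
f(s)=s^{2\kappa}\prod_k\det G_k(s).
\end{equation}
Let $\nu$ be the order of vanishing of $f$ at $0$. We claim that $\nu\le2\kappa$. We may assume that $\nu>0$. Then $\varepsilon=-(\log|f|)''$ is the sum of $\nu s^{-2}$ and a function analytic at $0$, and hence $(\log\varepsilon)''=2s^{-2}+O(1)$. The inequality in Lemma \ref{lem:toda} yields $2\ge\nu/\kappa$, as claimed. By \eqref{eq:order}, all $G_k(0)$ are nondegenerate. By continuity they have the required signatures.

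The matrix $G(0)$ represents the form on $\Gr$ which pairs $x\in\Gr_i$ and $y\in\Gr_j$ to
$$\frac{\langle L^{n-i-j}x,y\rangle}{(n-i-j)!}$$
if $i+j\le n$, and to zero otherwise. An element $x$ as in the statement is orthogonal to $\Gr_j$ for all $j<k$ with respect to this form. Its square therefore has sign $(-1)^k$. In particular $L^{n-2k}$ is injective on $\Gr_k$, and $d_k=d_{n-k}$.
\end{proof}

\subsection{An a priori estimate}
We now apply Lemma \ref{lem:toda} near $s=\infty$.

\begin{proposition}\label{prop:bound}
Consider a positive system which has a Morse decomposition with gap $\delta$, and assume that the eigenvalues of $\phi$ lie in an interval of length $\ell$. Then the norms $\|\Gamma_k\|$ are bounded by a constant depending only on $\delta$, $\ell$, and $d_0,\ldots,d_n$.
\end{proposition}

\begin{proof}
Let $D$ be the manifold of all flags in $E$ with the given dimensions which are polarized by $\langle\cdot,\cdot\rangle$. Such a flag splits $E$ into Euclidean spaces $U_0,\ldots,U_n$, and the tangent space to $D$ at this flag is $\bigoplus_{i<j}{\rm Hom}(U_i,U_j)$. The Hilbert--Schmidt norm defines a Riemannian metric on $D$. The Morse decomposition gives a point $o\in D$ and graph coordinates around it. Up to isomorphism, all of this depends only on $d_0,\ldots,d_n$.

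The curve $\gamma(s)=e^{s\phi/2}V_\bullet$, $s>0$, lies in $D$. Its velocity is $L/2$, so its speed is $\frac12\sqrt{\varepsilon}$. In graph coordinates it is given by the maps $e^{s\phi/2}\Gamma_ke^{-s\phi/2}$. Hence $\gamma(s)\to o$ and $\varepsilon(s)=O(e^{-\delta s})$ as $s\to\infty$.

We make this decay uniform. Assume that $L\neq0$ and put $g=\log\varepsilon$. As $g$ is convex, the decay implies $g'\le-\delta$ everywhere. By Lemma \ref{lem:toda}, the function $\frac12(g')^2-\varepsilon/\kappa$ is nonincreasing. Its limit at infinity is positive, so $-g'\ge\sqrt{2\varepsilon/\kappa}$. This means that $(\varepsilon^{-1/2})'\ge(2\kappa)^{-1/2}$ on $(0,\infty)$, and so $\varepsilon(1)\le2\kappa$. Therefore
$$\varepsilon(s)\le2\kappa e^{-\delta(s-1)}\quad\text{for }s\ge1.$$
This also holds if $L=0$.

It follows that the distance from $\gamma(s)$ to $o$ is at most $\sqrt{2\kappa}\,\delta^{-1}e^{-\delta(s-1)/2}$. There is thus a number $s_0$, depending only on $\delta$ and the $d_j$, such that $\|e^{s_0\phi/2}\Gamma_ke^{-s_0\phi/2}\|\le1$ for all $k$. We conclude that $\|\Gamma_k\|\le e^{s_0\ell/2}$.
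\end{proof}

\section{Changing the symplectic form}\label{sec:deform}

\subsection{Invariance under deformations}

\begin{proposition}\label{prop:deform}
Consider a continuous family of systems $\cS_\tau$, $\tau\in[0,1]$, with Morse decompositions which depend continuously on $\tau$ and have a common gap. If one $\cS_\tau$ is positive, then all of them are.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:large} and compactness, there is $s_0$ such that $B_s$ polarizes for all $s\ge s_0$ and all $\tau$. By Proposition \ref{prop:hr}, $\cS_\tau$ is positive if and only if its matrix $G(s)$ polarizes for all $s$ in the compact interval $[0,s_0]$. Since $G$ is jointly continuous in $(s,\tau)$, this is an open condition on $\tau$. It is closed by Lemmas \ref{lem:toda} and \ref{lem:closed}, because none of the functions $f$ vanishes identically.
\end{proof}

\begin{corollary}\label{cor:forms}
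Let $T$ act on $(M,\omega_0)$ in a Hamiltonian fashion with finitely many fixed points, and let $\xi$ be generic. Let $\omega_1$ be an invariant symplectic form which gives the same numbers $\lambda_p$. Then $\cS(\xi)$ is positive for $\omega_0$ if and only if it is positive for $\omega_1$.
\end{corollary}

\begin{proof}
The action is Hamiltonian for $\omega_1$, since $H^1(M)=0$. The flag and the numbers $|e_p(\xi)|$ depend only on the $T$-manifold, and the sign of $e_p(\xi)$ is $(-1)^{\lambda_p}$. So the two systems differ only in their operators $\phi^0$ and $\phi^1$, and they have the same $E_j$ and $\Gamma_k$. If the entry of $\Gamma_k$ leading from $p$ to $q$ is nonzero, then $\phi^0_p>\phi^0_q$ and $\phi^1_p>\phi^1_q$ by Lemma \ref{lem:ham}. Proposition \ref{prop:deform} therefore applies to the operators $(1-\tau)\phi^0+\tau\phi^1$.
\end{proof}

\subsection{Example: K\"ahler manifolds}

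\begin{proposition}\label{prop:kahler}
The system of a holomorphic Hamiltonian circle action with finitely many fixed points on a compact K\"ahler manifold is positive.
\end{proposition}

\begin{proof}
Choose $\tau_0>0$ such that $1+\tau\phi_p>0$ for all $p$ and all $0<\tau<\tau_0$. For such $\tau$ put
$$Q_{m,\tau}(x,y):=\langle(1+\tau\phi)^mx,y\rangle.$$
We first show that these forms polarize the flag for large $m$. Let $m\ge n$ and $r=2k+m+1-n$, and write $H^*(BS^1)=\bR[u]$. The K\"ahler quotient of $M\times\bC^r$ by the diagonal circle at the level $\Phi-\frac12|z|^2=-1/\tau$ is a compact K\"ahler manifold $X\cong M\times_{S^1}S^{2r-1}$ of complex dimension $2k+m$. Its cohomology is $H^*_{S^1}(M)/(u^r)$, its K\"ahler class is $\varpi+u/\tau$, and $\int_X$ is the coefficient of $u^{r-1}$ in $\int_M$. As $k<r$, we have $H^{2k}(X)=V_k$. The hard Lefschetz theorem for $X$ thus says that $Q_{m,\tau}$ is nondegenerate on $V_k$. In particular its signature on $V_k$ does not depend on $\tau$. For one fixed $\tau$ and all large $m$ it polarizes, by the proof of Lemma \ref{lem:large} with $m\log(1+\tau\phi)$ in place of $s\phi$. Hence $Q_{m,\tau}$ polarizes for all large $m$ and all $0<\tau<\tau_0$.

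Now put $m_k=m-2k$ and
$$g_m(\tau):=\prod_{k=0}^n\det(Q_{m_k,\tau}|_{V_k}).$$
We claim that $\log|g_m|$ is concave on $(0,\tau_0)$ for large $m$. For a given $\tau$, the spaces $U_k=(1+\tau\phi)^{-k}V_k$ form a flag. It is polarized by $Q_{m,\tau}$, because $Q_{m,\tau}|_{U_k}$ is isometric to $Q_{m_k,\tau}|_{V_k}$. The self-adjoint map $Z=\phi(1+\tau\phi)^{-1}$ sends $U_k$ into $U_{k+1}$. As in Lemma \ref{lem:toda}, we write $Z=\theta+A-\theta^*$ in the orthogonal splitting of this flag. Let $\theta_j$ and $A_j$ be the restrictions to the $j$-th summand, and $\Pi_k$ the orthogonal projection onto $U_k$.

The $\tau$-derivative of $Q_{m_k,\tau}$ is $Q_{m_k,\tau}(m_kZ\,\cdot,\cdot)$, and $Z'=-Z^2$. We differentiate the determinant twice and then conjugate by $(1+\tau\phi)^{-k}$, which commutes with $Z$. The result is
\begin{align*}
\big(\log|\det(Q_{m_k,\tau}|_{V_k})|\big)''&=m_k^2\tr\big(\Pi_kZ(1-\Pi_k)Z\big)-m_k\tr(\Pi_kZ^2)\\
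&=-m_k(m_k-1)|\theta_k|^2+2m_k\sum_{j<k}|\theta_j|^2-m_k\sum_{j\le k}|A_j|^2.
\end{align*}
In the sum over $k$, the coefficient of $|\theta_j|^2$ is at most $2nm-m_j(m_j-1)$. This is negative for large $m$, which proves the claim.

Finally, $g_m(s/m)\to f(s)$ as $m\to\infty$. By Lemmas \ref{lem:large} and \ref{lem:closed}, the system is positive.
\end{proof}

\section{A positivity criterion}\label{sec:index}

Let $c_0>c_1>\cdots>c_{n+1}$ be real numbers. We say that a system of degree $n$ is \emph{separated} by these numbers if there is an orthogonal, $\phi$-invariant decomposition $E=E_0\oplus\cdots\oplus E_n$ such that, for every $j$, the space $E_j$ has dimension $d_j$, the form $(-1)^j\langle\cdot,\cdot\rangle$ is positive definite on it, and the eigenvalues of $\phi|_{E_j}$ lie in $(c_{j+1},c_j)$.

\begin{theorem}\label{thm:separated}
A separated system is positive, and $E_0,\ldots,E_n$ is a Morse decomposition of it.
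\end{theorem}

The proof uses two standard tools from the theory of self-adjoint matrix polynomials, namely counting eigenvalues by signatures and companion matrices; see \cite{GLR}. We begin with a lemma.

\begin{lemma}\label{lem:stay}
Consider a continuous family of systems, parametrized by an interval, such that no $c_j$ is ever an eigenvalue of $\phi$. If one member is separated by $c_0,\ldots,c_{n+1}$, then all of them are, and the spaces $E_j$ vary continuously.
\end{lemma}

\begin{proof}
Let $\sigma(t)$ be the signature of $\langle(t-\phi)\,\cdot,\cdot\rangle$. The numbers $\sigma(c_j)$ are constant in the family. Hence every member satisfies $\sigma(c_j)-\sigma(c_{j+1})=2(-1)^jd_j$. The jump of $\sigma$ across a real eigenvalue $a$ has absolute value at most $2\dim\ker(a-\phi)$. So the eigenspaces with eigenvalues in $(c_{j+1},c_j)$ have total dimension at least $d_j$. Since $\sum_jd_j=\dim E$, equality holds and $\phi$ is diagonalizable. Let $E_j$ be the sum of these eigenspaces. Then $\sigma(c_j)-\sigma(c_{j+1})$ is twice the signature of $E_j$, so $E_j$ is definite of sign $(-1)^j$. Being spectral subspaces, the $E_j$ vary continuously.
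\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:separated}]
We use induction on $n$. The case $n=0$ is trivial, so let $n\ge1$. We will deform the system, through separated systems, until the part generated by $V_0$ splits off.

{\it Step 1: Two definite forms on $V_0$.} Let $\pi(t)=\prod_{i=1}^n(t-c_i)$. It has sign $(-1)^j$ on $(c_{j+1},c_j)$, so $\langle\pi(\phi)\,\cdot,\cdot\rangle$ is positive definite on $E$. For $v,v'\in V_0$ we have $\langle\phi^iv,v'\rangle=0$ if $i<n$. Hence
$$v\cdot v':=\langle\phi^nv,v'\rangle=\langle\pi(\phi)v,v'\rangle$$
is an inner product on $V_0$. We use it to identify $V_0$ with $\bR^{d}$, where $d=d_0$.

Define the symmetric matrices $\Psi_j$ by $\Psi_jv\cdot v'=\langle(c_j-\phi)^{-1}v,v'\rangle$. We claim that
\begin{equation}\label{eq:psi}
(-1)^j\Psi_j\ \text{is positive definite for }0\le j\le n+1.
\end{equation}
Put $\pi_j(t)=\pi(t)/(t-c_j)$ for $1\le j\le n$, and $\pi_0=\pi_{n+1}=\pi$. The polynomial $(\pi_j(c_j)-\pi_j(t))/(c_j-t)$ has degree less than $n$. Therefore
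$$\pi_j(c_j)\,\Psi_jv\cdot v=\langle\pi_j(\phi)(c_j-\phi)^{-1}v,v\rangle.$$
For $v\ne0$ the right hand side is positive if $j=0$ and negative if $j\ge1$. The number $\pi_j(c_j)$ is positive if $j=0$ and has sign $(-1)^{j-1}$ if $j\ge1$. This proves \eqref{eq:psi}.

{\it Step 2: A normal form.} Let $W_k=V_0+\phi V_0+\cdots+\phi^kV_0$ and $W=W_n$. The pairing of $\phi^iV_0$ with $\phi^jV_0$ is zero for $i+j<n$ and is the inner product above for $i+j=n$. So these sums are direct, $W$ is nondegenerate, and the orthogonal space of $W_{n-1-k}$ in $W$ is $W_k$. We identify $W$ with the space of $\bR^d$-valued polynomials $a(t)$ of degree at most $n$, and write $\ell(a)$ for the coefficient of $t^n$. Then $\langle v,a\rangle=v\cdot\ell(a)$ for $v\in V_0$.

Put $E'=W^\perp$ and $V_k'=V_k\cap E'$. The orthogonal projection of $V_k$ to $W$ is orthogonal to $W_{n-1-k}$, and hence lies in $W_k$. Thus $V_k=W_k\oplus V'_k$. In particular $V_0'=0$ and $V'_{n-1}=E'$.

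There are a monic matrix polynomial $R(t)$ of degree $n+1$, a linear map $C:\bR^d\to E'$, and a self-adjoint endomorphism $\phi'$ of $E'$ such that
\begin{equation}\label{eq:normal}
\phi a=\big(ta-R\,\ell(a)\big)+C\ell(a)\quad(a\in W),\qquad\phi x=C^*x+\phi'x\quad(x\in E').
\end{equation}
Here $C^*x\in V_0$ is defined by $C^*x\cdot v=\langle x,Cv\rangle$. Indeed, the first formula defines $R$ and $C$, and the second follows because $\phi$ is self-adjoint. Note that $\phi'V'_k\subset V'_{k+1}$.

The map $a\mapsto ta-R\,\ell(a)$ is multiplication by $t$ on $W=\bR^d[t]/R\,\bR^d[t]$. It is self-adjoint, being the compression of $\phi$ to $W$. Writing $\Res$ for the coefficient of $t^{-1}$ in the expansion at infinity, we have
\begin{equation}\label{eq:res}
\langle a,a'\rangle=\Res\big(a(t)\cdot R(t)^{-1}a'(t)\big),\qquad a,a'\in W.
\end{equation}
This is clear for constant $a$, and follows in general by self-adjointness. Applying it to $v$ and the class of $t^iv'$, for all $i\ge0$, shows that $R$ is symmetric.

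Conversely, we may keep $E'$, $\phi'$, and the flag, and replace $R$ by any symmetric monic matrix polynomial of degree $n+1$ and $C$ by any linear map. Then \eqref{eq:normal} and \eqref{eq:res} again define a system on the orthogonal sum $W\oplus E'$.

{\it Step 3: The deformation.} Let $c=c_j$. We first check that $c-\phi'$ is invertible. If $(c-\phi')x=0$, then $(c-\phi)x=-C^*x$ lies in $V_0$. Since $x$ is orthogonal to $V_0$, this gives $\Psi_jC^*x=0$. So $C^*x=0$ by \eqref{eq:psi}, and then $x=0$.

For $v\in V_0$, the equation $(c-\phi)(a+x)=v$ reads
\begin{equation}\label{eq:solve}
x=(c-\phi')^{-1}C\ell(a),\qquad(c-t)a+R\,\ell(a)-C^*x=v.
\end{equation}
Setting $t=c$ gives $\Theta_j\ell(a)=v$, where
$$\Theta_j:=R(c_j)-C^*(c_j-\phi')^{-1}C.$$
As $\ell(a)=\Psi_jv$, we have $\Theta_j=\Psi_j^{-1}$. Equations \eqref{eq:solve} with $v=0$ also show, for any choice of $R$ and $C$, that $c_j$ is not an eigenvalue of $\phi$ as long as $\Theta_j$ is invertible.

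Choose a monic polynomial $\chi$ of degree $n+1$ with one root in each interval $(c_{j+1},c_j)$. For $\tau\in[0,1]$, let $\cS_\tau$ be the system given by
$$R_\tau=(1-\tau)R+\tau\chi I,\qquad C_\tau=\sqrt{1-\tau}\,C.$$
Its matrices $\Theta_j$ are $(1-\tau)\Psi_j^{-1}+\tau\chi(c_j)I$. They are definite of sign $(-1)^j$, by \eqref{eq:psi}. By Lemma \ref{lem:stay}, every $\cS_\tau$ is separated.

The system $\cS_1$ is the orthogonal sum of $d$ copies of Example \ref{ex:cpn} and of $(E',V'_\bullet,\phi')$. The latter summand has $d_j-d_0$ eigenvalues in $(c_{j+1},c_j)$, in particular none for $j=0$ and $j=n$. It is zero if $n=1$. If $n\ge2$, changing the sign of its form and lowering all indices by one turns it into a separated system of degree $n-2$. By Example \ref{ex:cpn} and the induction hypothesis, the theorem holds for $\cS_1$.

{\it Step 4: Conclusion.} Let $J$ be the set of all $\tau$ for which the spaces $E_j$ of $\cS_\tau$ satisfy Definition \ref{def:morse}(ii). It is open in $[0,1]$ and contains $1$. For $\tau\in J$, condition (iii) is automatic, and the gap can be chosen independently of $\tau$, because the eigenvalues stay away from the $c_j$. Let $J_1$ be the component of $J$ which contains $1$. By Proposition \ref{prop:deform}, $\cS_\tau$ is positive for $\tau\in J_1$. By Proposition \ref{prop:bound}, the maps $\Gamma_k$ are uniformly bounded on $J_1$. A limit of graphs of uniformly bounded maps is a graph, so $J_1$ is closed. Hence $J_1=[0,1]$, and the theorem holds for the given system $\cS_0$.
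\end{proof}

Combining the theorem with Proposition \ref{prop:hr}, we obtain a criterion which involves only the Betti numbers, the signs of the fixed points, and the assignment of a class of degree two.

\begin{corollary}\label{cor:top}
Let $S^1$ act smoothly on a compact oriented manifold $M$ of dimension $2n$ with $H^{\rm odd}(M)=0$ and finite fixed point set $P$. Let $\varpi\in H^2_{S^1}(M)$, and write $\varpi|_p=\phi_pu$ and $e_{S^1}(T_pM)=e_pu^n$. Assume that $P=P_0\sqcup\cdots\sqcup P_n$, where
\begin{itemize}
\item $P_j$ has $b_{2j}(M)$ elements and $(-1)^je_p>0$ for $p\in P_j$;
\item $\phi_p>\phi_q$ whenever $p\in P_i$, $q\in P_j$, and $i<j$.
\end{itemize}
Then the image of $\varpi$ in $H^2(M)$ satisfies the hard Lefschetz theorem and the Hodge--Riemann relations.
\end{corollary}

\begin{remark}
The assumption on the cardinalities cannot be omitted. An equivariant connected sum $\bC P^2\#\bC P^2$ has three fixed points with $e_p>0$ and one with $e_p<0$. Since $\sum_p1/e_p=\sum_p\phi_p/e_p=0$, the value of $\phi$ at the last point is a weighted average of the other three. So for generic $\varpi$ all the other assumptions are satisfied. But the intersection form is definite of rank two, and the Hodge--Riemann relations fail.
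\end{remark}

\section{Passing to the strata}\label{sec:strata}

We return to a Hamiltonian action of a torus $T$ on $M$ with finitely many fixed points. If $K\subset T$ is a subtorus, then any component $F$ of $M^K$ is a Hamiltonian $T$-manifold of the same kind. Its systems are denoted $\cS_F(\xi)$.

\begin{theorem}\label{thm:strata}
If $\cS(\xi)$ is positive for one generic $\xi$, then the action on $M$ is positive. So is the action on every component of $M^K$, for every subtorus $K$.
\end{theorem}

We need an asymptotic formula. Fix $\xi_1\in\t$ and a generic $\xi_2$, and let $K$ be the closure of $\exp(\bR\xi_1)$. For each component $F$ of $M^K$, let $\mu_F$ be the value of $\Phi^{\xi_1}$ on $F$. Split the normal bundle of $F$ as $\nu_F^+\oplus\nu_F^-$ according to the signs of the weights on $\xi_1$, and let $n_F^\pm$ be the complex ranks. Choose a homogeneous basis $x_{F,i}$ of $H^*_{T/K}(F)$. By Morse--Bott theory \cite{Ki}, $H^*_T(M)$ has a homogeneous basis $a_{F,i}$ such that $a_{F,i}$ restricts to $e_T(\nu_F^-)x_{F,i}$ on $F$, and to zero on all $F'\ne F$ with $\mu_{F'}\ge\mu_F$. We use these bases to form the matrices $G_M$ and $G_F$ of \eqref{eq:G}.

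Evaluate equivariant classes at $\xi=r\xi_1+\sigma\xi_2$, where $r$ is large and $|\sigma|/r$ is small. We can then write
$$\frac{e_T(\nu_F^-)}{e_T(\nu_F^+)}=(-1)^{n_F^-}c_F\,r^{n_F^--n_F^+}\rho_F,$$
where $c_F>0$ is a constant, $\rho_F\to1$ as $r\to\infty$ uniformly for bounded $\sigma$, and $\rho_F|_p=1+O(|\sigma|/r)$ for $p\in F^T$. Put
$$G_F^r(\sigma):=\Big(\int_Fx_{F,i}\,x_{F,j}\,\rho_F\,e^{\varpi-r\mu_F}\Big)_{i,j}.$$
As $r\to\infty$, this converges to $G_F(\sigma\xi_2)$, uniformly for bounded $\sigma$.

\begin{lemma}\label{lem:blocks}
Multiply the rows and the columns of $G_M(r\xi_1+\sigma\xi_2)$ which belong to $F$ by $(c_Fr^{n_F^--n_F^+}e^{r\mu_F})^{-1/2}$. There are $\alpha,\eta>0$ such that the resulting matrix is
$$\bigoplus_F(-1)^{n_F^-}G_F^r(\sigma)+O(e^{-\eta r})$$
as $r\to\infty$, uniformly for $|\sigma|\le\alpha r$.
\end{lemma}

\begin{proof}
Localize $\int_Ma_{F,i}a_{F',j}e^\varpi$ to $M^K$. If $F=F'$, the contribution of $F$ gives the stated block. Any other component $F''$ with a nonzero contribution satisfies $2\mu_{F''}<\mu_F+\mu_{F'}$. Representing all classes by equivariant forms, we see that this contribution is at most a polynomial in $r$ times $e^{r\mu_{F''}+b|\sigma|}$, for some constant $b$. It remains to take $\alpha$ small.
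\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strata}]
A \emph{chamber} is a connected component of the set of generic elements of $\t$.

{\it Step 1: Positivity of $\cS(\xi)$ depends only on the chamber of $\xi$.} On a chamber the numbers $\lambda_p$ are constant, and the entries of $\Gamma_k$ are continuous rational functions of $\xi$. Suppose that the entry leading from $p$ to $q$ does not vanish identically. By Lemma \ref{lem:ham}, the linear function $\Phi(p)-\Phi(q)$ is then positive on a dense subset of the chamber, hence on the whole chamber. So Proposition \ref{prop:deform} applies to any segment in the chamber. We may thus speak of positive chambers.

{\it Step 2: If $\cS(\xi)$ is positive, then so is $\cS(-\xi)$.} The second system has the same flag, and its forms are $(-1)^nB_{-s}$. The map $e^{-s\phi}$ is an isometry from $(V_{n-1-k},B_{-s})$ onto the $B_s$-orthogonal complement of $V_k$. The latter is nondegenerate of signature
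$$\sum_{j>k}(-1)^jd_j=(-1)^n\sum_{j\le n-1-k}(-1)^jd_j,$$
as required.

In the next two steps, $\xi_2$ lies in a positive chamber and $\xi_1$ lies in the closure of that chamber.

{\it Step 3: The systems $\cS_F(\xi_2)$ are positive.} For $r>0$ the element $r\xi_1+\xi_2$ lies in the positive chamber. Apply Lemma \ref{lem:blocks} at $s(r\xi_1+\xi_2)$, with $s>0$ fixed and $r\to\infty$. We find that the function $f$ of $\cS(r\xi_1+\xi_2)$, multiplied by a factor of the form $e^{a_r+b_rs}$, converges pointwise. Up to sign, the limit is a power of $s$ times a product of determinants of leading blocks of the matrices $G_F(s\xi_2)$, and every leading block occurs. This limit is not identically zero, by Lemma \ref{lem:large} applied to the manifolds $F$. By Lemmas \ref{lem:toda} and \ref{lem:closed} it has no zero in $(0,\infty)$. Hence all $\cS_F(\xi_2)$ are positive.

{\it Step 4: The system $\cS(\xi_1-\beta\xi_2)$ is positive for small $\beta>0$.} By Steps 2 and 3 and Proposition \ref{prop:hr}, the matrix $G_F(\sigma\xi_2)$ polarizes for every real $\sigma$. We claim that there is a constant $b$ with the following property: if $\alpha$ is small, $r$ is large, and $|\sigma|\le\alpha r$, then $G_F^r(\sigma)$ polarizes and the inverses of its leading blocks have norm at most $e^{b(1+|\sigma|)}$.

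For $\sigma\ne0$, the matrix $G^r_F(\sigma)$ is the matrix $G(|\sigma|)$ of $\cS_F(\pm\xi_2)$, with the contribution of each fixed point multiplied by $\rho_F|_p\in[\frac12,2]$. As in the proof of Lemma \ref{lem:large}, a change of basis turns any leading block into the sum of a diagonal matrix with entries $\pm\rho_F|_p$, of the required signature, and a term $O(e^{-\delta|\sigma|})$. For $|\sigma|\ge1$ the norm of this change of basis grows at most exponentially in $|\sigma|$. This proves the claim for $|\sigma|\ge\sigma_0$, with $\sigma_0$ independent of $r$. For $|\sigma|\le\sigma_0$ the claim follows from the uniform convergence to $G_F(\sigma\xi_2)$.

Now take $\alpha<\eta/(2b)$. For large $r$, the error term in Lemma \ref{lem:blocks} then affects neither the nondegeneracy nor the signature of any leading block. Since $a_{F,i}$ has degree $2n_F^-+\deg x_{F,i}$, we conclude that there is $r_0$ such that
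$$G_M(r\xi_1+\sigma\xi_2)\ \text{polarizes for all }r\ge r_0\text{ and }|\sigma|\le\alpha r.$$

On the other hand, $G_M(0)$ polarizes by Proposition \ref{prop:hr}. Letting $\xi$ tend to $\xi_1$ inside the positive chamber, we deduce from \eqref{eq:order} and Lemmas \ref{lem:toda} and \ref{lem:closed} that $G_M(r\xi_1)$ polarizes for all $r\ge0$. So $G_M$ polarizes on a neighborhood of the segment $[0,r_0]\,\xi_1$. For small $\beta$, these two regions cover the ray through the generic element $\xi_1-\beta\xi_2$. This completes Step 4.

Taking $\xi_1$ in the interior of a wall, we see from Steps 1 and 4 that any chamber adjacent to a positive chamber is positive. Hence all chambers are positive. Finally, given a subtorus $K$, choose $\xi_1$ such that $\exp(\bR\xi_1)$ is dense in $K$. It lies in the closure of some chamber. By Step 3, every component $F$ of $M^K$ has a positive system. By what we have just proved, the action on $F$ is positive.
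\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, except for (ii)]
In case (a), the system $\cS(\xi)$ is separated, by Lemma \ref{lem:ham}, and hence positive, by Theorem \ref{thm:separated}. The action is positive by Theorem \ref{thm:strata}. Case (c) is Corollary \ref{cor:forms}. In case (b), apply Proposition \ref{prop:kahler} to a generic circle in $T$. By Theorem \ref{thm:strata} the action is positive for the K\"ahler form, and by (c) it is positive for $\omega$. Statement (i) follows from Theorem \ref{thm:strata} and Proposition \ref{prop:hr}.
\end{proof}

\section{A finiteness theorem}\label{sec:finite}

We come back to the question of Ginzburg, Guillemin, and Karshon. By \emph{fixed point data} we mean a finite set $P$ together with $n$ nonzero weights and a value $\Phi(p)\in\t^*$ for each $p\in P$. For any Hamiltonian $T$-manifold with these data, $H^*_T(M;\bZ)$ is a subalgebra of $H_T^*(P;\bZ)$. The following is the precise form of Theorem \ref{main}(ii).

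\begin{theorem}\label{thm:finite}
As $M$ runs over all positive Hamiltonian $T$-manifolds with given fixed point data, only finitely many subalgebras $H^*_T(M;\bZ)\subset H^*_T(P;\bZ)$ occur. In particular, there are only finitely many possibilities for the ring $H^*(M;\bZ)$ together with its Chern classes.
\end{theorem}

\begin{proof}
Fix a generic $\xi$ in the integral lattice. We first show that there are only finitely many possible flags $V_\bullet(\xi)$. The fixed point data determine the form $\langle\cdot,\cdot\rangle$, the operator $\phi$, and the spaces $E_j$. As a gap we may take the smallest positive difference of two values of $\phi$. By Proposition \ref{prop:bound}, the entries of $\Gamma_k$ in the standard basis of $\bR^P$ are bounded in terms of the data. On the other hand, the classes $\tau_p$ in the proof of Lemma \ref{lem:ham} take integer values at $\xi$. By Cramer's rule, the entries of $\Gamma_k$ become integers when multiplied by $\prod_p\Lambda_p(\xi)$. So there are finitely many possibilities for $\Gamma_k$.

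Next, by the Chang--Skjelbred lemma \cite{CS}, $H^*_T(M;\bQ)$ is the intersection of the subalgebras $H^*_T(M^K;\bQ)$ of $H^*_T(P;\bQ)$. Here $K$ runs over the identity components of the kernels of the weights, a finite set determined by the data. For each such $K$, the components $F$ of $M^K$ induce one of finitely many partitions of $P$. The partition determines the fixed point data of each $F$. By Theorem \ref{thm:strata} and the first paragraph, there are finitely many possibilities for the flag of $\cS_F(\xi)$. Since $T/K$ is a circle, this flag determines $H^*_{T/K}(F;\bQ)$, and hence $H^*_T(F;\bQ)$. Thus only finitely many subalgebras $H^*_T(M;\bQ)$ occur.

Fix one of them, and let $\mathcal L$ be its intersection with $H^*_T(P;\bZ)$. Any $x\in\mathcal L$ is a sum $\sum_pg_p\tau_p$, where the $g_p$ are polynomials with rational coefficients. Let $\Lambda=\prod_p\Lambda_p$ and let $m$ be the greatest common divisor of its coefficients; both are determined by the data. By Cramer's rule, $\Lambda g_p$ has integer coefficients, and by Gauss's lemma so does $mg_p$. Therefore
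$$m\mathcal L\subset H^*_T(M;\bZ)\subset\mathcal L.$$
The module $H^*_T(M;\bZ)$ is generated in degrees at most $2n$, and $\mathcal L/m\mathcal L$ is finite in each degree. This proves the first claim. The second follows, because $H^*(M;\bZ)$ is the quotient of $H^*_T(M;\bZ)$ by the ideal generated by $H^2(BT;\bZ)$, and the equivariant Chern classes are determined by the weights.
\end{proof}

The finite ambiguity cannot be removed.

\begin{example}
Let $S^1$ act on $\bC P^2$ with exponents $0,1,3$, and label the three fixed points by these numbers. Consider the diagonal action on $\bC P^2\times\bC P^2$, with moment map normalized by $\Phi(i,j)=-i-j$. The four weights at $(0,1)$ are pairwise distinct. So are the four weights at $(0,3)$, and they agree with those at $(3,0)$.

Let $M'$ be the blow-up at $(0,1)$ and $(0,3)$, and let $M''$ be the blow-up at $(0,1)$ and $(3,0)$, all of the same small size. These are K\"ahler manifolds with isolated fixed points and the same fixed point data. Each of them has exactly one fixed point on each of the levels $0$, $-1$, and $-3$. The image of $H^2_{S^1}$ under restriction to these three points is spanned by the functions $1$, $i$, and $j$. For $M'$ the points are $(0,0)$, $(1,0)$, $(3,0)$, and the image has dimension two. For $M''$ they are $(0,0)$, $(1,0)$, $(0,3)$, and the image has dimension three. Hence no identification of the fixed point data carries $H^*_{S^1}(M')$ to $H^*_{S^1}(M'')$.
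\end{example}

\end{document}
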